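\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{lma}{Lemma}[section]
\newtheorem{thm}[lma]{Theorem}
\newtheorem{prp}[lma]{Proposition}
\newtheorem{thmIntro}{Theorem}
\renewcommand{\thethmIntro}{\Alph{thmIntro}}
\theoremstyle{definition}
\newtheorem{pgr}[lma]{}
\newtheorem{dfn}[lma]{Definition}
\newtheorem{rmk}[lma]{Remark}
\newtheorem{qst}[lma]{Question}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Sep}{\mathfrak{S}}
\newcommand{\ca}{$C^*$-algebra}
\newcommand{\andSep}{\quad\text{and}\quad}
\DeclareMathOperator{\Cu}{Cu}
\DeclareMathOperator{\her}{her}
\DeclareMathOperator{\linSpan}{span}

\title{Automatic continuity of homomorphisms from $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46H40, 46L05; Secondary 19K14, 46M07}

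\begin{document}

\begin{abstract}
A problem going back to Albrecht and Dales asks for which \ca{s} every homomorphism into a Banach algebra is continuous.
We solve it for separable \ca{s}: under the Continuum Hypothesis, this happens exactly when the ultrapower has only finitely many irreducible representations in each finite dimension.
The condition is sufficient in ZFC, and for arbitrary \ca{s}.

Our criterion amounts to a uniform divisibility property of the Cuntz semigroup.
By verifying this property, we prove the conjecture of Albrecht and Dales for all \ca{s} of stable rank one, of real rank zero, or of finite nuclear dimension.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Sinclair \cite{Sin74}, which builds on the work of Bade and Curtis \cite{BC60}, every homomorphism from a \emph{unital} \ca{} without finite-dimensional representations into a Banach algebra is continuous.
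At the other extreme, Dales \cite{Dal79} and Esterle \cite{Est78} used the Continuum Hypothesis (CH) to construct discontinuous homomorphisms from every infinite-dimensional, commutative \ca{}.
Solovay and Woodin showed that this cannot be done in ZFC alone; see \cite{DW87}.

It is thus natural to ask: \emph{Assuming CH, for which \ca{s} is every homomorphism into a Banach algebra continuous?}
Albrecht and Dales \cite{AD83} proved that such an algebra must satisfy
\begin{itemize}
\item[(AD)] in each finite dimension, there are only finitely many irreducible representations up to unitary equivalence,
\end{itemize}
and they conjectured that (AD) is also sufficient.

The conjecture was confirmed for $AW^*$-algebras in \cite{AD83}, and for AF-algebras and some other inductive limits by Ermert \cite{Erm96}.
Further partial results are due to Somerset \cite{Som91} and Runde \cite{Run94}.
The case of commutative range was settled by Laursen \cite{Lau87}: under CH, a separable \ca{} has a discontinuous homomorphism into a commutative Banach algebra if and only if its algebraic commutator ideal has infinite codimension.
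To our knowledge, no characterization was available for arbitrary range, even for simple \ca{s}.

We obtain one from the approach that Thiel and Vilalta \cite{TV23} developed for the Global Glimm Problem.
They encode $\ast$-homomorphisms $C_0((0,1],M_k)\to A$ as divisors in the Cuntz semigroup, and they merge many divisors into few by moving divisibility into complements.
We merge infinitely many divisors, one finite family for each spectral scale of a strictly positive element, and we keep track of multiplicities.

Let $A^{(k)}$ be the common kernel of the representations of $A$ of dimension less than~$k$.
Thus (AD) says that each $A^{(k)}$ has finite codimension.
Call a \ca{} \emph{uniformly weakly $k$-divisible} if a fixed number of $k$-fold divisors suffices to approximately dominate any of its positive elements; see Definition~\ref{dfn:Uniform}.
Our main technical result is a theorem of ZFC:

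\begin{thmIntro}[\ref{prp:Continuity}]
Let $A$ be a \ca{} such that, for every $k$, the ideal $A^{(k)}$ has finite codimension and is uniformly weakly $k$-divisible.
Then every homomorphism from $A$ into a Banach algebra is continuous.
\end{thmIntro}

The hypothesis is also necessary, and it says that the ultrapower $A_\U$ along a free ultrafilter on $\NN$ satisfies (AD).
This gives the answer to the question above:

\begin{thmIntro}[\ref{prp:Main}]
Assume CH, and let $A$ be a \ca{} that is separable or, more generally, has cardinality at most $2^{\aleph_0}$.
The following are equivalent:
\begin{enumerate}
\item $A_\U$ has only finitely many irreducible representations in each finite dimension;
\item for every $k$, the ideal $A^{(k)}$ has finite codimension and is uniformly weakly $k$-divisible;
\item every homomorphism from $A$ into a Banach algebra is continuous;
\item every homomorphism from $A$ into a matrix algebra over a commutative Banach algebra is continuous.
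\end{enumerate}
\end{thmIntro}

Only the implication from (4) to (2) uses CH and the bound on the cardinality.
We do not know if that bound can be removed; see Question~\ref{qst:Large}.
Examples of Robert and R{\o}rdam \cite{RR13} show that $A_\U$ cannot be replaced by $A$ in~(1); see Remark~\ref{rmk:Sharp}.

In Section~\ref{sec:Classes} we prove that uniformity comes for free in several large classes.
For stable rank one, this rests on quantitative forms of the two conditions isolated in \cite{TV23}, ideal-filteredness and property~(V).
The original conjecture follows for these classes, each of which contains all AF-algebras:

\begin{thmIntro}[\ref{prp:AD}]
Let $A$ be a \ca{} of stable rank one, of real rank zero, or of finite nuclear dimension.
If $A$ satisfies \textup{(AD)}, then every homomorphism from $A$ into a Banach algebra is continuous.
Under CH, the converse holds as well.
\end{thmIntro}

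The proof of Theorem~A has two parts.
A discontinuous homomorphism produces a proper dense ideal $I$ in some $\sigma$-unital hereditary subalgebra $B$.
In Section~\ref{sec:Ideals} we show that $B/I$ is never generated by one element as an ideal.
In Section~\ref{sec:Gluing} we show that uniform divisibility forces it to be so generated.

\section{Preliminaries}

Homomorphisms are linear and multiplicative, but are not assumed to be continuous or to preserve an involution.
Ideals are two-sided linear subspaces, and are closed only when we say so.
We fix a free ultrafilter $\U$ on $\NN$, and write $A_\U$ for the quotient of $\ell^\infty(A)$ by the sequences that tend to zero along $\U$.
For $a\in A_+$ we set $\her(a):=\overline{aAa}$, and $a^{\oplus k}$ denotes the diagonal sum of $k$ copies of~$a$.

\begin{pgr}
We refer to \cite{APT18} for the Cuntz semigroup $\Cu(A)$, for Cuntz subequivalence~$\precsim$, and for the way-below relation $\ll$.
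The class $[a]$ is the supremum of the classes $[(a-\varepsilon)_+]$, each of which is way-below $[a]$.
Addition is compatible with $\ll$ and with suprema of increasing sequences.
Further, by \cite[Proposition~4.6]{APT18} and \cite[Proposition~5.1.1]{Rob13}:
\begin{itemize}
\item[(O5)] If $x'\ll x$, $y'\ll y$ and $x+y\leq z$, then $x'+c\leq z\leq x+c$ for some $c$ with $y'\ll c$.
\item[(O6)] If $x'\ll x\leq y+z$, then $x'\ll v+w$ for some $v\leq x,y$ and $w\leq x,z$.
\end{itemize}
The Cuntz semigroup of a hereditary subalgebra is identified with an ideal of $\Cu(A)$.
The \emph{scale} $\Sigma_A$ is the upward directed set of those $x$ with $x\leq[a]$ for some $a\in A_+$.

We use two standard facts, also for matrices over $A$.
\begin{itemize}
\item[(C1)] If $s$ is self-adjoint in the unitization, $s_+\in A$, and $s\leq b\in A_+$, then $s_+\precsim b$, because $s_+^3\leq s_+bs_+$.
In particular, for positive elements, $a\leq b+c$ implies $[(a-\varepsilon)_+]\leq[b]+[(c-\varepsilon)_+]$.
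\item[(C2)] If $a\precsim b$ and $\varepsilon>0$, then there is $X$ with $X^*X=(a-\varepsilon)_+$ and $XX^*\in\her(b)$; see \cite[Proposition~2.4]{Ror92}.
\end{itemize}
\end{pgr}

\begin{pgr}
A \emph{Glimm map of degree $k$} is a $\ast$-homomorphism $\varphi\colon C_0((0,1],M_k)\to A$.
We write $\varphi_{11}$ for the image of the function $t\mapsto te_{11}$, so that $k[\varphi_{11}]\in\Sigma_A$.
Conversely:
\begin{itemize}
\item[(C3)] If $z'\ll z$ and $kz\leq[b]$ with $b\in A_+$, then there is a Glimm map $\varphi$ of degree~$k$ into $\her(b)$ with $z'\leq[(\varphi_{11}-\frac34)_+]$.
\end{itemize}
This is \cite[Lemma~2.4]{RR13}, followed by a reparametrization $t\mapsto\min\{1,t/\eta\}$ of the cone.

Glimm maps lift along quotient maps, by \cite[Theorem~10.2.1]{Lor97}.
A nonzero Glimm map of degree $k$ exists exactly when $A$ has an irreducible representation of dimension at least $k$; see \cite[Proposition~3.10]{RR13}.
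Hence $A^{(k)}$ is the closed ideal generated by the elements $\varphi_{11}$, for $\varphi$ of degree $k$.
For a closed ideal $J$ we have $J^{(k)}=J\cap A^{(k)}$.
In particular, $D:=A^{(k)}$ satisfies $D^{(k)}=D$.
\end{pgr}

The following lemma moves divisibility into a complement.
It is a quantitative form of \cite[Proposition~7.8]{TV24}, which plays the same role in the proof of \cite[Proposition~6.2]{TV23}.
The point is that the error is $kv$ rather than $\infty v$.

\begin{lma}
\label{prp:Push}
Let $z'\ll z$ and $kz\leq v+w$ in $\Cu(A)$.
Then there exists $y$ such that
\[
y\leq z,\quad ky\leq w,\andSep z'\leq y+kv.
\]
\end{lma}
\begin{proof}
Write $v=[a]$, $w=[b]$ and $z=[c]$, and choose $c_0=(c-\delta)_+$ with $z'\leq[c_0]$.
By (C2), there is a $2\times k$ matrix $X$ with $X^*X=c_0^{\oplus k}$ and $XX^*\in\her(a\oplus b)$.
Let $X_1,X_2$ be its rows, and set $T:=X_1^*X_1$ and $t:=k\sum_iT_{ii}$.
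Then $[T]\leq v$, and so $[t]\leq kv$.

Since $T$ is a positive $k\times k$ matrix, we have $T\leq k(T_{11}\oplus\ldots\oplus T_{kk})\leq t^{\oplus k}$.
Therefore
\[
(c_0-t)^{\oplus k}\leq X_2^*X_2\precsim b.
\]
By (C1), the class $y:=[(c_0-t)_+]$ satisfies $ky\leq w$ and $y\leq[c_0]\leq z$.
Finally, $c_0\leq(c_0-t)_++t$ gives $z'\leq y+kv$.
\end{proof}

\section{Ultrapowers and uniform divisibility of the Cuntz semigroup}

In this section we translate condition (AD) for $A_\U$ into a statement about $\Cu(A)$; see Proposition~\ref{prp:Ultra}.
For unital algebras, the link between weak divisibility and small representations of ultraproducts is due to Robert and R{\o}rdam \cite{RR13}.

\begin{dfn}
\label{dfn:Uniform}
For $x\in\Cu(A)$, let $w_k(x)$ be the least $N$ such that $x\leq z_1+\ldots+z_N$ for some $z_i$ with $kz_i\in\Sigma_A$.
If there is no such $N$, we set $w_k(x):=\infty$.
We call $A$ \emph{uniformly weakly $k$-divisible} if
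\[
\sup\{w_k(x'):x'\ll x\in\Sigma_A\}<\infty.
\]
\end{dfn}

The function $w_k$ is monotone and subadditive.
For $b\in A_+$, put
\[
\nu_k(b):=w_k\big([(b-\tfrac12)_+]\big).
\]
By functional calculus, $A$ is uniformly weakly $k$-divisible if and only if $\nu_k$ is bounded on the positive contractions.
A positive element of $A^{(k)}$ is a limit of finite sums of elements $y^*\varphi_{11}y$.
Hence, if $A=A^{(k)}$, then $w_k(x')$ is finite whenever $x'\ll x\in\Sigma_A$.

\begin{lma}
\label{prp:UltraPre}
Let $A$ be a \ca{}.
\begin{enumerate}
\item If $(b_n)_n$ is a bounded sequence in $A_+$ with $\nu_k(b_n)\to\infty$, then its class $b\in A_\U$ has distance at least $\frac12$ from $(A_\U)^{(k)}$.
\item If $A$ is uniformly weakly $k$-divisible, then $(A_\U)^{(k)}=A_\U$.
\end{enumerate}
\end{lma}
\begin{proof}
(1) Otherwise there are Glimm maps $\varphi^{i}$ of degree $k$ and elements $y_i\in A_\U$ with $\|b-\sum_{i=1}^Ny_i^*\varphi^{i}_{11}y_i\|<\frac12$.
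Lift the maps and the elements to $\ell^\infty(A)$.
Then (C1) gives $\nu_k(b_n)\leq N$ for all $n$ in some set from $\U$, which is impossible.

(2) Let $N$ be the supremum in Definition~\ref{dfn:Uniform}.
Let $b\in(A_\U)_+$ have the positive lift $(b_n)_n$, and let $\varepsilon>0$.
Since $[(b_n-2\varepsilon)_+]\ll[(b_n-\varepsilon)_+]\ll[b_n]$, we get from (C3) Glimm maps $\varphi^{i,n}$ of degree $k$ with
\[
[(b_n-2\varepsilon)_+]\leq\sum_{i=1}^N[(\varphi^{i,n}_{11}-\tfrac34)_+].
\]
By (C2), we can write $(b_n-3\varepsilon)_+=\sum_ix_{i,n}^*x_{i,n}$ with $g(\varphi^{i,n}_{11})x_{i,n}=x_{i,n}$, where $g(t)=\min\{1,2t\}$.
The sequences $(x_{i,n})_n$ are bounded, and $(\varphi^{i,n})_n$ defines a Glimm map into $A_\U$.
Thus $(b-3\varepsilon)_+\in(A_\U)^{(k)}$.
\end{proof}

\begin{prp}
\label{prp:Ultra}
The ideal $(A_\U)^{(k)}$ has finite codimension in $A_\U$ if and only if $A^{(k)}$ has finite codimension in $A$ and is uniformly weakly $k$-divisible.
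\end{prp}
\begin{proof}
Set $D:=A^{(k)}$.
Then $D_\U$ is a closed ideal of $A_\U$ with quotient $(A/D)_\U$.
The backward implication therefore follows from Lemma~\ref{prp:UltraPre}(2).

Now let $(A_\U)^{(k)}$ have finite codimension.
A finite-dimensional representation $\pi$ of $A$ extends to $A_\U$ by $(a_n)_n\mapsto\lim_\U\pi(a_n)$.
Hence $A\cap(A_\U)^{(k)}\subseteq D$, and $D$ has finite codimension.

Suppose that $D$ is not uniformly weakly $k$-divisible.
Computing $w_k$ and $\nu_k$ in~$D$, we construct $b_n\in D_+$ with
\[
\|b_n\|\leq2,\quad\nu_k(b_n)\geq n,\andSep\|b_nb_m\|\leq\tfrac1n\ \text{ for } m<n.
\]
Given $b_1,\ldots,b_{n-1}$, choose a contraction of the form $v=(v_0-\varepsilon)_+$, with $v_0\in D_+$, such that $\|(1-v)b_m\|\leq\frac1{2n}$ for $m<n$.
Then $w_k([v])<\infty$.
Every positive contraction $b\in D$ satisfies $b\leq2vbv+2(1-v)b(1-v)$, and so
\[
\nu_k(b)\leq w_k([v])+\nu_k\big(2(1-v)b(1-v)\big).
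\]
We may thus take $b_n:=2(1-v)b(1-v)$ for a suitable $b$.

The sequences $(b_{2^r(2n+1)})_n$, for $r\in\NN$, define pairwise orthogonal, positive elements of $D_\U$.
By Lemma~\ref{prp:UltraPre}(1), none of them belongs to $(D_\U)^{(k)}=D_\U\cap(A_\U)^{(k)}$.
This contradicts the finite codimension of $(A_\U)^{(k)}$.
\end{proof}

\section{Uniformly divisible $C^*$-algebras}
\label{sec:Classes}

In this section we show that a \ca{} $D$ with $D=D^{(k)}$ is uniformly weakly $k$-divisible if it has stable rank one (Theorem~\ref{prp:SR1}), real rank zero (Theorem~\ref{prp:RR0}), or finite nuclear dimension (Theorem~\ref{prp:DimNuc}).

Let $D$ be separable and of stable rank one.
Then any two elements of $\Cu(D)$ have an infimum, by \cite[Theorem~3.8]{APRT22}.
Moreover, $\Cu(D)$ has weak cancellation: if $a+c\leq b+c'$ and $c'\ll c$, then $a\leq b$; see \cite[Theorem~4.3]{RW10}.
Applying (O6) to every $a'\ll a$, we obtain a quantitative form of ideal-filteredness:
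\begin{equation}
\label{eq:Filter}
a\leq b+nc\quad\Longrightarrow\quad a\leq b+n(a\wedge c).
\end{equation}

The next lemma merges divisors at a bounded cost.
For $k=2$ its proof follows \cite[Lemmas~5.5, 6.1 and Theorem~6.3]{TV23}; compare also \cite[Section~5]{APRT22}.
Put $C_1:=2$ and $C_k:=4kC_{k-1}^2$.

\begin{lma}
\label{prp:Merge}
Let $D$ be separable and of stable rank one.
Assume that
\[
ky_1,\ldots,ky_r\leq x\andSep t\ll m(y_1+\ldots+y_r)
\]
in $\Cu(D)$.
Then there exists $y$ with $ky\leq x$ and $t\ll mC_k^{r-1}y$.
\end{lma}
\begin{proof}
For fixed $k$, it is enough to prove:

$(\ast)$ If $ky_1,ky_2\leq x$ and $t\ll y_1+y_2$, then $t\leq C_ky$ for some $y$ with $ky\leq x$.

Indeed, in the situation of the lemma, choose $t'\ll y_1+y_2$ with $t\ll m(t'+y_3+\ldots+y_r)$.
Applying $(\ast)$ to $t'$ lowers $r$ by one and multiplies $m$ by $C_k$.

We prove $(\ast)$ by induction on $k$.
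For $k=1$ take $y=x$.
Let $k\geq2$, and choose $y_i''\ll y_i'\ll y_i$ with $t\ll y_1''+y_2''$.
Applying (O5) to $y_i'+(k-1)y_i\leq x$, we get $c_i$ with
\[
y_i''+c_i\leq x\leq y_i'+c_i,\andSep(k-1)y_i'\leq c_i.
\]
Set $c:=c_1\wedge c_2$ and $u_0:=y_1'\wedge y_2'$.
Lemma~\ref{prp:Push}, applied to $ky_1'\leq y_2'+c_2$, gives $u_1\leq y_1'$ with $ku_1\leq c_2$ and $y_1''\leq u_1+ky_2'$.
By \eqref{eq:Filter}, we have $y_1''\leq u_1+ku_0$.
Define $u_2$ symmetrically.
Then
\[
(k-1)u_j\leq c\ \text{ for } j=0,1,2,\andSep t\ll2k(u_0+u_1+u_2).
\]
Put $C:=2kC_{k-1}^2$.
The lemma for $k-1$ yields $u$ with $(k-1)u\leq c$ and $t\ll Cu$.

Choose $u'\ll u$ with $t\leq Cu'$, and then $c'$ with $(k-1)u'\ll c'\ll c$.
By (O5), there is $f$ with
\[
(k-1)u'+f\leq x\leq c'+f.
\]
We have $y_i''+c\leq x\leq f+c'$, so $y_i''\leq f$ by weak cancellation.
Hence $t\leq2f$.
The element $y:=u'\wedge f$ satisfies $ky\leq x$, and two applications of \eqref{eq:Filter} give $t\leq C(t\wedge u')\leq2Cy=C_ky$.
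\end{proof}

\begin{thm}
\label{prp:SR1}
Let $D$ be a \ca{} of stable rank one with $D=D^{(k)}$.
Then $D$ is uniformly weakly $k$-divisible.
\end{thm}
\begin{proof}
We obtain a bound that depends only on $k$.
Both assumptions are separably inheritable in the sense of \cite[II.8.5]{Bla06}, so we may assume that $D$ is separable.
Let $x$ be the class of a strictly positive element, which is the largest element of $\Sigma_D$, and let $t\ll x$.

Choose $t\ll t_1\ll t_2\ll x$.
Since $w_k(t_2)<\infty$, Lemma~\ref{prp:Merge} gives $y$ with $ky\leq x$ such that $t_1$ is below a multiple of $y$.
Thus there are $n$ and $y$ with
\[
ky\leq x,\andSep t\ll x\wedge ny.
\]
Fix such a pair with $n$ minimal.
Since $w_k(t)\leq n$, it suffices to bound $n$.

\textbf{Claim:} \emph{For each $K\geq k$ there is $v\leq y$ with $Kv\leq x$ and $t\ll x\wedge(K^2y+nv)$.}

For $K=k$ take $v=y$.
Given $v$ for some $K$, choose $\tilde t$ with $t\ll\tilde t\ll x\wedge(K^2y+nv)$, and $v'\ll v$ with $\tilde t\leq K^2y+nv'$.
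By (O5), there is $c$ with $Kv'+c\leq x\leq Kv+c$.
Using \eqref{eq:Filter} twice, we get
\[
\tilde t\leq Ky+(\tilde t\wedge c)\leq Ky+K^2y+n(c\wedge v').
\]
Since $(K+1)(c\wedge v')\leq x$, the element $c\wedge v'$ works for $K+1$.
The claim follows.

Write $C:=C_k$, and apply the claim with $K:=2Ck$.
Put $z:=2Cv$ and $m:=\max\{K^2,\lceil n/2C\rceil\}$.
Then $kz\leq x$, and there is $\tilde t$ with $t\ll\tilde t\ll x\wedge m(y+z)$.
Lemma~\ref{prp:Merge} gives $\tilde y$ with $k\tilde y\leq x$ and $\tilde t\leq mC\tilde y$.
By minimality,
\[
n\leq mC\leq\max\{CK^2,\tfrac n2+C\},
\]
and therefore $n\leq CK^2$.
\end{proof}

For unital algebras, the next result follows from work of Perera and R{\o}rdam \cite[Proposition~5.7]{PR04}.

\begin{thm}
\label{prp:RR0}
Let $D$ be a \ca{} of real rank zero with $D=D^{(k)}$.
Then $D$ is uniformly weakly $k$-divisible.
\end{thm}
\begin{proof}
Every element of $\Cu(D)$ is the supremum of an increasing sequence of classes of projections \cite{CEI08}, and $D$ has an approximate unit of projections.
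It is therefore enough to show $w_k([p])\leq2k-1$ for every projection $p\in D$.
Since $[p]\ll[p]$, we find classes of projections $z_1,\ldots,z_r$ and a projection $P\in D$ with $[p]\leq\sum_jz_j$ and $kz_j\leq[P]$.

We construct classes of projections $y_j$ with $ky_j\leq[P]$ such that $z_1,\ldots,z_j$ are below a multiple of $y_j$.
Start with $y_1:=z_1$.
Given $y_j$, write $[P]=ky_j+w$.
Lemma~\ref{prp:Push} gives $y'$ with $ky'\leq w$ and $z_{j+1}\leq y'+k^2y_j$.
Since $z_{j+1}\ll z_{j+1}$, we may take $y'$ to be the class of a projection, and we set $y_{j+1}:=y_j+y'$.

With $y:=y_r$ we have $[p]\leq ny$ for some $n$.
This inequality also holds in the Murray--von Neumann monoid $V(D)$, which has refinement by \cite[Lemma~2.3]{AP96}.
In a refinement monoid, it implies that $y=\sum_{j=0}^nv_j$ and $[p]=\sum_{j=0}^njv_j$ for suitable $v_j$; see \cite[Lemma~1.9]{Weh92}.
Then $z:=\sum_j\lfloor j/k\rfloor v_j$ satisfies $kz\leq[p]\leq kz+(k-1)y$.
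\end{proof}

The last case combines arguments of Winter and Zacharias \cite[Section~3]{WZ10} and of Robert and R{\o}rdam \cite[Section~3]{RR13}.

\begin{thm}
\label{prp:DimNuc}
Let $D$ be a \ca{} of nuclear dimension $m<\infty$ with $D=D^{(k)}$.
Then $D$ is uniformly weakly $k$-divisible.
\end{thm}
\begin{proof}
By \cite[Proposition~3.2]{WZ10}, there are finite-dimensional algebras $F_\lambda=\bigoplus_{i=0}^mF_\lambda^{i}$, completely positive contractions $\psi_\lambda\colon D\to F_\lambda$, and maps $\varphi_\lambda\colon F_\lambda\to D$ with the following properties.
Each $\varphi_\lambda$ is a completely positive, order zero contraction on each $F_\lambda^i$.
Further, $\varphi_\lambda\psi_\lambda\to\mathrm{id}$ pointwise, and $\psi_\lambda(a)\psi_\lambda(a')\to0$ for orthogonal $a,a'\in D_+$.

Let $b\in D_+$, and let $p_\lambda$ be the unit of the sum of the blocks of $F_\lambda$ of size less than~$k$.
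Then $p_\lambda\psi_\lambda(b)\to0$.
Otherwise, a limit point of compressions of the $\psi_\lambda$ to such blocks is a nonzero order zero map $D\to M_d$ with $d<k$.
Its support $\ast$-homomorphism \cite{WZ09} would contradict $D=D^{(k)}$.

Hence, for large $\lambda$, we have $[(b-\frac12)_+]\leq\sum_{i=0}^m[\varphi_\lambda(q_i)]$, where $q_i$ is the unit of $(1-p_\lambda)F_\lambda^i$.
Let the blocks under $q_i$ have sizes $r_j\geq k$ and minimal projections $f_j$.
Then $z_i:=\sum_j\lfloor r_j/k\rfloor[\varphi_\lambda(f_j)]$ satisfies $kz_i\leq[\varphi_\lambda(q_i)]\leq(2k-1)z_i$.
Thus $\nu_k(b)\leq(m+1)(2k-1)$.
\end{proof}

\section{Continuity ideals}
\label{sec:Ideals}

In this section we isolate three algebraic properties of the continuity ideal of a homomorphism; see Proposition~\ref{prp:ContIdeal}.
We then show that the quotient by a proper ideal with these properties is not singly generated; see Theorem~\ref{prp:NoGenerator}.

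Gardella, Kitamura and Thiel \cite[Theorem~A, Corollary~B]{GKT} proved that an ideal $I$ of a \ca{} is semiprime if and only if $I_+$ is closed under roots.
In this case $I$ is spanned by $I_+$, it is hereditary, and each of its elements is a product of two of its elements.
Maximal ideals are prime, so this applies to them.

We also need the following form of polar decomposition, \cite[II.3.2.1]{Bla06}:
\begin{itemize}
\item[(P)] If $x^*x\leq Kc$ for some $K>0$ and $c\geq0$, and if $0<\alpha<\frac12$, then $x=uc^\alpha$ for some $u$ in the algebra.
\end{itemize}

\begin{dfn}
A dense ideal $I$ of a \ca{} $B$ is \emph{admissible} if:
\begin{itemize}
\item[(I1)] $I_+$ is closed under roots;
\item[(I2)] every sequence of pairwise orthogonal elements of $B_+$ has a term in $I$;
\item[(I3)] if $a,y,z\in B$ and $a-yaz\in I$, then $a\in I$.
\end{itemize}
\end{dfn}

If $I$ is admissible in $B$, then $I\cap B_0$ is admissible in $B_0$ for every hereditary subalgebra $B_0$.
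Density holds because $bIb\subseteq I\cap B_0$ for $b\in(B_0)_+$.

We record one more observation.
\begin{itemize}
\item[(Q)] If a closed ideal $L$ has infinite codimension in a \ca{}, then there is a sequence of pairwise orthogonal, positive elements outside $L$.
\end{itemize}
To see this, lift a positive element of the quotient with infinite spectrum, and apply functions with disjoint supports.

Apart from (I3), the next result goes back to Sinclair \cite{Sin74,Sin76}.
We include the short proof.

\begin{prp}
\label{prp:ContIdeal}
Let $\theta\colon A\to E$ be a homomorphism from a \ca{} into a Banach algebra, and set
\[
I:=\{a\in A:x\mapsto\theta(ax)\text{ is continuous}\},\andSep J:=\overline I.
\]
Then $J$ is a closed ideal of finite codimension in $A$, and $I$ is admissible in $J$.
If $I=J$, then $\theta$ is continuous.
\end{prp}
\begin{proof}
Let $\Sep$ be the closed subspace of all limits $\lim_n\theta(a_n)$, where $a_n\to0$.
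It is invariant under left multiplication by $\theta(A)$, which gives a homomorphism $\lambda\colon A\to B(\Sep)$.
By \cite[Lemma~1.3]{Sin76}, we have $I=\ker\lambda$.
The stability lemma \cite[Lemma~1.6]{Sin76} states that, for every sequence $(a_n)_n$ in $A$, the spaces $\overline{\lambda(a_1\cdots a_n)\Sep}$ are eventually constant.

To prove (I1), let $a\in A_+$.
The spaces $Y_t:=\overline{\lambda(a^t)\Sep}$ decrease with $t>0$.
Given $t$, the stability lemma for $a_n:=a^{t/2^n}$ yields $0<t'<t''<t$ with $Y_{t'}=Y_{t''}$.
Applying $\lambda(a^{t''-t'})$ repeatedly, we see that $Y_s$ is constant for $s\geq t'$.
As $t$ was arbitrary, $Y_s$ does not depend on $s$.
This gives (I1).

Next, let $c_1,c_2,\ldots$ be pairwise orthogonal, positive contractions in $A$, and put $a_n:=\sum_{j\geq n}2^{-j}c_j$.
We have $c_ma_1\cdots a_{m+1}=0$.
For large $m$, the stability lemma therefore gives $c_ma_1\cdots a_m\in I$.
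This element is a nonzero scalar multiple of $c_m^{m+1}$, so $c_m\in I$.
This proves (I2), and $J$ has finite codimension by (Q).

If $y\in J$, then $\lambda(y)=\lambda(y_1)$ for elements $y_1$ of arbitrarily small norm.
Homomorphisms do not increase the spectral radius, so $\lambda(y)$ is quasinilpotent.
If $a-yaz\in I$, then $\lambda(a)=\lambda(y)^n\lambda(a)\lambda(z)^n\to0$.
This proves (I3).

Finally, assume that $I=J$.
By Cohen's factorization theorem, every null sequence in $J$ has the form $(ax_n)_n$ with $a\in J$ and $x_n\to0$.
Hence $\theta$ is continuous on $J$, and therefore on $A$.
\end{proof}

\begin{lma}
\label{prp:Multiplier}
Let $I$ be an admissible ideal of $B$, and let $k$ be sufficiently large.
Then $f(\Psi_{11})B\subseteq I$ for every Glimm map $\Psi$ of degree $k$ into the multiplier algebra $M(B)$, and every continuous function $f$ that vanishes near $0$.
\end{lma}
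\begin{proof}
Since $I=I^2$, the set $\tilde I:=\{m\in M(B):mB\subseteq I\}$ is an ideal of $M(B)$.
Let $L$ be its closure.

Suppose that $L$ has infinite codimension.
By (Q), there are pairwise orthogonal, positive $m_n\notin\tilde I$.
Choose $b_n\in B$ with $m_nb_n\notin I$.
By (P) and (I1), the pairwise orthogonal elements $m_nb_nb_n^*m_n$ lie outside $I$.
This contradicts (I2).

Thus $M(B)/L$ is finite-dimensional, and $\Psi_{11}\in L$ as soon as $k^2>\dim M(B)/L$.
Then $f(\Psi_{11})$ lies in the Pedersen ideal of $L$, which is contained in the dense ideal~$\tilde I$.
\end{proof}

The next proof shows that no maximal ideal contains an admissible ideal.
For maximal ideals of nonunital \ca{s} in general, see \cite{LM26}.
Property (I3) concerns a single product $yaz$, while ideal membership involves a sum of products.
We use (I2) to find a hereditary subalgebra in which one summand dominates.

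\begin{thm}
\label{prp:NoGenerator}
Let $I$ be an admissible ideal of $B$.
If $B=I+\linSpan BeB$ for some $e\in B$, then $I=B$.
\end{thm}
\begin{proof}
Suppose that $I\neq B$, so that $e\notin I$.
Let $Q$ be maximal among the ideals that contain $I$ but not $e$.
Then $Q$ is a maximal ideal.
In particular, it is hereditary and closed under roots.

\textbf{Claim:} \emph{There is $a\in B_+\setminus Q$ such that, for all orthogonal $b,c\in\her(a)_+$, we have $b\in Q$ or $c\in I$.}

Otherwise, starting from any $a_0\in B_+\setminus Q$, we find orthogonal, positive elements $a_{n+1}\notin Q$ and $c_{n+1}\notin I$ in $\her(a_n)$, for all $n$.
The elements $c_n$ are pairwise orthogonal, which contradicts (I2).

Fix $a$ as in the claim.
Since $a^{12}\notin Q$, maximality gives $B=Q+\linSpan Ba^{10}B$.
Write $a=q+\sum_{i=1}^ny_ia^{10}z_i$ with $q\in Q$.
Multiplying by $a$ on the right, we get for some $K>0$ that
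\[
a^4=(a^2)^*a^2\leq t_0+\sum_{i=1}^nt_i,\quad\text{where}\quad t_0:=Kaq^*qa\in Q,\quad t_i:=Kaz_i^*a^{20}z_ia.
\]
The self-adjoint elements $s_i:=t_i-\frac1{2n}a^4$ lie in $\her(a)$, and $\frac12a^4\leq t_0+\sum_i(s_i)_+$.
Hence $(s_i)_+\notin Q$ for some $i\geq1$.
By the claim, $p:=(s_i)_-$ belongs to $I$.

We have $a^4\leq2n(t_i+p)=X^*X$, where
\[
X:=\sqrt{2n}\begin{pmatrix}\sqrt K\,a^{10}z_ia\\ p^{1/2}\end{pmatrix}.
\]
Further, $XX^*$ is bounded by a multiple of $d:=a^{20}\oplus p$.
By operator monotonicity, $a^2\leq(X^*X)^{1/2}$, and $(XX^*)^{1/6}$ is bounded by a multiple of $d^{1/6}$.
Thus (P) gives $u\in B$ and $u'\in M_2(B)$ with
\[
a=u(X^*X)^{1/6},\andSep(XX^*)^{1/12}=u'd^{1/20}.
\]
Let $X=v|X|$ be the polar decomposition.
The column $r:=v(X^*X)^{1/24}$ has entries $r_1,r_2\in B$, and $(X^*X)^{1/6}=r^*(XX^*)^{1/12}r$.
Writing $ur^*u'=(y,y')$, we obtain
\[
a=ur^*u'd^{1/20}r=yar_1+y'p^{1/20}r_2.
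\]
The last summand lies in $I$ by (I1).
Now (I3) gives $a\in I\subseteq Q$, a contradiction.
\end{proof}

\section{Divisibility at each scale vs.\ algebraic generation}
\label{sec:Gluing}

In this section we prove the main technical result, Theorem~\ref{prp:Continuity}.
Uniform divisibility supplies finitely many Glimm maps at each spectral scale of a strictly positive element.
We move them into spectral windows, where they add up to finitely many Glimm maps into the multiplier algebra.
What is lost in the move is dominated by a coarser scale.

We first need to turn a sequence of Cuntz inequalities into a single equation.
The successive correction by unitaries is modelled on \cite[Theorem~3]{CEI08}.
The Halmos dilation replaces the assumption of stable rank one made there, at the price of a second copy of $b$.

\begin{lma}
\label{prp:Glue}
Let $b\in M_r(B)_+$, and let $\delta_1\geq\delta_2\geq\ldots>0$.
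Let $e_n,e_n'\in B$ be positive contractions with
\[
e_n'e_n=e_n=e_{n+1}e_n,\andSep e_n'\precsim(b-\delta_n)_+.
\]
Set $a:=\sum_n2^{-n}\delta_ne_n$.
Then $a^2=Y^*(b^2\oplus b^2)Y$ for some $Y\in M_{2r,1}(B)$.
\end{lma}
\begin{proof}
Put $b_n:=(b-\delta_n)_+$ and $H_n:=\overline{b_nM_{r,1}(B)}$, so that $H_n\subseteq H_{n+1}$.
By (C2), there is $v_n\in H_n$ with $v_n^*v_n=2(e_n'-\frac12)_+$.
Then $v_n$ is a contraction and $v_n^*v_ne_n=e_n$.
Consider the contraction $x_n:=v_nv_{n+1}^*\in\her(b_{n+1})$ and the unitary
\[
W_n:=\begin{pmatrix}x_n&(1-x_nx_n^*)^{1/2}\\(1-x_n^*x_n)^{1/2}&-x_n^*\end{pmatrix}\in M_2\big(\her(b_{n+1})+\CC1\big).
\]
Since $v_{n+1}^*v_{n+1}e_n=e_n$, we have $x_nv_{n+1}e_n=v_ne_n$ and $x_n^*x_nv_{n+1}e_n=v_{n+1}e_n$.
Therefore
\[
W_n\begin{pmatrix}v_{n+1}e_n\\0\end{pmatrix}=\begin{pmatrix}v_ne_n\\0\end{pmatrix}.
\]

Set $Z_n:=W_1\cdots W_{n-1}\binom{v_n}{0}$, which lies in $H_n\oplus H_n$.
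Then $Z_n^*Z_n=v_n^*v_n$ and $Z_{n+1}e_n=Z_ne_n$.
For $m\geq n$ it follows that $Z_me_n=Z_ne_n$, and hence
\[
(Z_ne_n)^*(Z_me_m)=e_nZ_m^*Z_me_m=e_ne_m.
\]
Consequently $Z:=\sum_n2^{-n}\delta_nZ_ne_n$ satisfies $Z^*Z=a^2$.

The function $h_n(t):=\delta_n/\max\{t,\delta_n\}$ is bounded by $1$, and $bh_n(b)\xi=\delta_n\xi$ for $\xi\in H_n$.
Thus $Z=(b\oplus b)Y$ for $Y:=\sum_n2^{-n}h_n(b)^{\oplus2}Z_ne_n$.
\end{proof}

\begin{prp}
\label{prp:Generator}
Let $I$ be an admissible ideal of $B$, let $e\in B$ be a strictly positive contraction, and write $x(s):=[(e-s)_+]$.
Assume that for all large $k$ there are $N\in\NN$ and $\bar s>0$ such that, for every $r>0$, we can find $z_1,\ldots,z_N$ with
\[
kz_i\leq[e],\andSep x(r)\leq x(\bar s)+z_1+\ldots+z_N.
\]
Then $B=I+\linSpan BeB$.
\end{prp}
\begin{proof}
Fix $k$ large enough for the assumption and for Lemma~\ref{prp:Multiplier}, together with $N$ and $\bar s$.
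For $0\leq s<t$, set $e_{s,t}:=g(e)$, where $g\geq0$ is continuous and nonzero exactly on $(s,t)$.

\textbf{Claim:} \emph{Let $0<s\leq\bar s$ and $r>0$.
For all sufficiently small $r'>0$ there are Glimm maps $\psi^1,\ldots,\psi^N$ of degree $k$ into $\her(e_{r',2s})$ such that}
\[
x(r)\leq(Nk+1)x(s)+\sum_{i=1}^N[(\psi^i_{11}-\tfrac34)_+].
\]

Take $z_i$ as in the assumption for $r/2$, and choose $z_i'\ll z_i$ with $x(r)\ll x(s)+\sum_iz_i'$.
We have $kz_i\leq[e]\leq x(s)+[e_{0,2s}]$.
Lemma~\ref{prp:Push} gives $y_i$ with
\[
ky_i\leq[e_{0,2s}],\andSep z_i'\leq y_i+kx(s).
\]
Choose $y_i''\ll y_i'\ll y_i$ with $x(r)\leq(Nk+1)x(s)+\sum_iy_i''$.
Since $ky_i'\ll[e_{0,2s}]$, we have $ky_i'\leq[e_{r',2s}]$ for all small $r'$.
Now (C3) proves the claim.

Let $f\in C_0((0,1])$ be positive.
Starting with $s_1:=\min\{\bar s,\frac18\}$, choose numbers $s_n>0$ inductively such that, for every $n\geq1$:
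\begin{itemize}
\item[(a)] $s_{n+1}\leq s_n/4$, and hence $s_n\leq2^{-n-2}$;
\item[(b)] $f\leq2^{-n}s_n$ on $(0,3s_{n+1}]$;
\item[(c)] the claim holds for $s=s_n$, $r=s_{n+2}$ and $r'=s_{n+3}$.
\end{itemize}
This is possible, since each condition only asks a term to be small compared with the preceding ones.
Let $\psi^{i,n}$ be the Glimm maps from (c), and set $m_{i,n}:=(\psi^{i,n}_{11}-\frac12)_+$.

Fix $i$ and a residue class $\rho$ modulo $4$.
For $n\in\rho$, the intervals $(s_{n+3},2s_n)$ are pairwise disjoint and shrink to $0$.
Hence $\Psi:=\sum_{n\in\rho}\psi^{i,n}$ converges pointwise in the strict topology, and it is a Glimm map into $M(B)$.
By Lemma~\ref{prp:Multiplier},
\[
m^{i,\rho}:=\sum_{n\in\rho}2^{-n}m_{i,n}=(\Psi_{11}-\tfrac12)_+^{1/2}\sum_{n\in\rho}2^{-n}m_{i,n}^{1/2}\in I.
\]
For $n\in\rho$, orthogonality and (a) give $(m^{i,\rho}-s_n)_+\geq2^{-n}(\psi^{i,n}_{11}-\frac34)_+$.
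Therefore the matrix
\[
b:=e^{\oplus(Nk+1)}\oplus\bigoplus_{i,\rho}m^{i,\rho}
\]
satisfies $x(s_{n+2})\leq[(b-s_n)_+]$ for every $n$.

Let $g_n,g_n'\colon[0,1]\to[0,1]$ be continuous functions such that $g_n$ is $0$ on $[0,2s_{n+2}]$ and $1$ on $[3s_{n+2},1]$, while $g_n'$ is $0$ on $[0,s_{n+2}]$ and $1$ on $[2s_{n+2},1]$.
Lemma~\ref{prp:Glue} applies with $e_n:=g_n(e)$, $e_n':=g_n'(e)$ and $\delta_n:=s_n$.
Setting $\alpha:=\sum_n2^{-n}s_ng_n$, we conclude that $\alpha(e)^2$ lies in the ideal $L:=I+\linSpan BeB$.

The function $\alpha$ is strictly positive on $(0,1]$.
On $[3s_{n+2},3s_{n+1}]$ we have $\alpha\geq2^{-n}s_n\geq f$ by (b).
Thus $f^3/\alpha^2\in C_0((0,1])$, and so $f(e)^3\in L$.
Since $f$ was arbitrary, $L$ contains $g(e)$ for every $g\in C_0((0,1])$.
By Cohen's factorization theorem, every element of $B$ has the form $g(e)y$ with $y\in B$.
Hence $L=B$.
\end{proof}

\begin{thm}
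\label{prp:Continuity}
Let $A$ be a \ca{} such that, for every $k$, the ideal $A^{(k)}$ has finite codimension and is uniformly weakly $k$-divisible.
Then every homomorphism from $A$ into a Banach algebra is continuous.
\end{thm}
\begin{proof}
Given a homomorphism, let $I$ and $J$ be as in Proposition~\ref{prp:ContIdeal}.
It suffices to show that every $h\in J_+$ belongs to $I$.

Since $A/J$ is finite-dimensional, there is $k_0$ with $A^{(k)}\subseteq J$ for all $k\geq k_0$.
For such $k$, let $N_k$ be a divisibility bound for $A^{(k)}$.
Let $v_k\in J$ be a positive contraction that lifts the unit of the finite-dimensional algebra $J/A^{(k)}$.
Then $u_k:=(2v_k-1)_+$ also lifts the unit, and $[u_k]\ll[v_k]$.

For $a\in J_+$ we have $a\leq2u_kau_k+2(1-u_k)a(1-u_k)$, and the second summand lies in $A^{(k)}$.
Using (C1), we obtain for each $m\geq1$ an element $c(a,m,k)\in J_+$ and classes $z_i$ with
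\begin{equation}
\label{eq:Witness}
[(a-\tfrac1m)_+]\leq[u_k]+z_1+\ldots+z_{N_k},\andSep kz_i\leq[c(a,m,k)].
\end{equation}

Every countable subset of $J$ is contained in $\her(d)$ for some positive contraction $d\in J$.
Choose $d_1$ such that $\her(d_1)$ contains $h$ and all $v_k$.
Inductively, choose $d_{j+1}$ such that $\her(d_{j+1})$ contains $d_j$ and all $c(d_j,m,k)$.
Put $e:=\sum_j2^{-j}d_j$ and $B:=\her(e)$.
Then $[e]=\sup_j[d_j]$.

For every $r>0$, we thus have $[(e-r)_+]\leq[(d_j-\frac1m)_+]$ for some $j$ and $m$.
Moreover, $[u_k]\ll[e]$, so $[u_k]\leq[(e-\bar s)_+]$ for some $\bar s>0$ that depends only on $k$.
By \eqref{eq:Witness}, the assumption of Proposition~\ref{prp:Generator} holds for $B$ and its admissible ideal $I\cap B$.
Hence $B=(I\cap B)+\linSpan BeB$.
Theorem~\ref{prp:NoGenerator} gives $I\cap B=B$, and so $h\in I$.
\end{proof}

\section{The problem of Albrecht and Dales}

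In this section we prove the converse of Theorem~\ref{prp:Continuity} and deduce the characterization announced in the introduction; see Theorem~\ref{prp:Main}.
We then combine it with the results of Section~\ref{sec:Classes}; see Theorem~\ref{prp:AD}.

The Continuum Hypothesis enters only through the following theorem of Esterle \cite{Est79}; see also \cite[Section~5.7]{Dal00}.
\emph{Assuming CH, every commutative complex algebra of cardinality $2^{\aleph_0}$ without identity and without zero divisors admits an algebra norm.}

\begin{lma}
\label{prp:Norm}
Assume CH.
Let $R$ be a unital, commutative complex algebra without zero divisors, and let $\chi$ be a character of $R$.
Let $\rho\colon A\to M_d(R)$ be a homomorphism from a \ca{}, with range of cardinality at most $2^{\aleph_0}$.
Assume that $0\neq\rho(J)\subseteq M_d(\ker\chi)$ for some closed ideal $J$.
Then $A$ has a discontinuous homomorphism into $M_d(E)$ for some commutative Banach algebra $E$.
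\end{lma}
\begin{proof}
We may assume that $R$ is generated by $1$ and the entries of $\rho(A)$.
Then $\ker\chi$ has cardinality $2^{\aleph_0}$, and it has no identity because $1$ is the only nonzero idempotent of $R$.
By Esterle's theorem, $R=\ker\chi+\CC1$ has an algebra norm.
Let $E$ be the completion.
It suffices to show that $\ker\rho$ is not closed.

Let $a\in J_+$ and $\varepsilon>0$, and set $u:=(a-\varepsilon)_+$.
Choose $u'\in J$ with $uu'=u$.
Then $\rho(u)(1-\rho(u'))=0$.
The determinant of $1-\rho(u')$ is nonzero, since $\chi$ maps it to $1$.
Hence $\rho(u)=0$.
Thus $J\cap\ker\rho$ is dense in $J$, but different from $J$.
\end{proof}

The first part of the next result is due to Albrecht and Dales \cite{AD83}.
For the second part, we replace representations by the approximate representations that a lack of uniformity provides, in the spirit of the almost characters of \cite{RR13}.

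\begin{prp}
\label{prp:Converse}
Assume CH, and let $A$ be a \ca{} satisfying one of the following:
\begin{enumerate}
\item $A$ does not satisfy \textup{(AD)};
\item $A$ has cardinality at most $2^{\aleph_0}$, and $A^{(k)}$ is not uniformly weakly $k$-divisible for some $k$.
\end{enumerate}
Then $A$ has a discontinuous homomorphism into a matrix algebra over a commutative Banach algebra.
\end{prp}
\begin{proof}
(1) Let $\pi_n\colon A\to M_d$ be pairwise inequivalent, irreducible representations.
Let $R$ be the quotient of $\ell^\infty$ by the sequences that vanish on a set from $\U$, and put $\chi:=\lim_\U$.
The sequence $(\pi_n)_n$ defines $\rho\colon A\to M_d(R)$.
The kernel $J$ of $\lim_\U\pi_n$ has finite codimension, so $\pi_n(J)\neq0$ for all large $n$.
Summing a suitable series of positive elements, we find $c\in J$ with $\pi_n(c)\neq0$ for all large $n$.
Now apply Lemma~\ref{prp:Norm}.

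(2) We have $k\geq2$.
Put $D:=A^{(k)}$ and $d:=k-1$.
Choose positive contractions $b_n\in D$ with $\nu_k(b_n)\geq n$, computed in $D$.

\textbf{Claim:} \emph{For each $m\geq1$ there is $n=n(m)$ with the following property.
For every set $F$ of $m$ contractions in $A$, there is a positive linear map $\omega\colon A\to M_d$, whose entries are functionals of norm at most $d$, such that}
\[
\|\omega(b_n)\|>\tfrac14,\andSep\|\omega(xy)-\omega(x)\omega(y)\|<2^{-m^2}\ \text{ for } x,y\in F.
\]

Suppose that, for some $m$ and every $n$, a set $F_n=\{x_{1,n},\ldots,x_{m,n}\}$ violates this.
Let $b,x_1,\ldots,x_m\in A_\U$ be the classes of the corresponding sequences.
By Lemma~\ref{prp:UltraPre}(1), some representation of $D_\U$ of dimension less than $k$ maps $b$ to an element of norm at least $\frac12$.
Extending it to $A_\U$ and adding a zero summand, we get a $\ast$-homomorphism $\pi\colon A_\U\to M_d$ with $\|\pi(b)\|\geq\frac12$.

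The formula $s(a\otimes e_{pq}):=\pi(a)_{pq}$ defines a positive functional of norm at most $d$ on $M_d(A)_\U$.
Consider the functionals $(a_n)_n\mapsto\lim_\U s_n(a_n)$, where the $s_n$ are positive functionals of norm at most $d$ on $M_d(A)$.
They form a convex set, whose supremum at a self-adjoint element $y$ is $d\|y_+\|$.
By the Hahn--Banach theorem, $s$ lies in the weak* closure of this set.

Approximate $s$ by such a functional on the elements $a\otimes e_{pq}$, where $a$ is $b$, some $x_i$, or some $x_ix_j$.
The maps $\omega_n(a):=(s_n(a\otimes e_{pq}))_{p,q}$ are positive.
If the approximation is good enough, then $\omega_n$ has the required properties for $F_n$, for all $n$ in a set from $\U$.
This contradiction proves the claim.

Let $\Lambda$ be the directed set of nonempty finite subsets of the unit ball of $A$, and let $\V$ be an ultrafilter on $\Lambda$ that contains all tails.
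For $F\in\Lambda$, let $\omega_F$ be given by the claim with $m=|F|$.
Set
\[
\mathfrak p:=\big\{t\in\ell^\infty(\Lambda):\lim\nolimits_\V2^{r|F|}t_F=0\text{ for all }r\in\NN\big\}.
\]
A function $t$ lies outside the ideal $\mathfrak p$ exactly when $|t_F|\geq2^{-r|F|}$ on a set from $\V$, for some $r$.
Hence $\mathfrak p$ is prime.
Put $R:=\ell^\infty(\Lambda)/\mathfrak p$ and $\chi:=\lim_\V$.

The maps $\omega_F$ define a linear map $\rho\colon A\to M_d(R)$.
It is multiplicative because $(2^{-|F|^2})_F\in\mathfrak p$.
The element $c:=\sum_m2^{-m}b_{n(m)}\in D$ satisfies $\|\omega_F(c)\|\geq2^{-|F|-2}$, so $\rho(c)\neq0$.
Finally, applying $\chi$ to the entries of $\rho$ gives a representation of $A$ of dimension less than $k$, which vanishes on $D$.
Thus Lemma~\ref{prp:Norm} applies with $J=D$.
\end{proof}

\begin{thm}
\label{prp:Main}
For a \ca{} $A$, consider the following conditions:
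\begin{enumerate}
\item $A_\U$ has only finitely many irreducible representations in each finite dimension;
\item for every $k$, the ideal $A^{(k)}$ has finite codimension and is uniformly weakly $k$-divisible;
\item every homomorphism from $A$ into a Banach algebra is continuous;
\item every homomorphism from $A$ into a matrix algebra over a commutative Banach algebra is continuous.
\end{enumerate}
Then $(1)\Leftrightarrow(2)\Rightarrow(3)\Rightarrow(4)$.
If CH holds and $A$ has cardinality at most $2^{\aleph_0}$, then all four conditions are equivalent.
\end{thm}
\begin{proof}
Proposition~\ref{prp:Ultra} gives the equivalence of (1) and (2).
Theorem~\ref{prp:Continuity} shows that (2) implies (3), which trivially implies (4).
Under the additional assumptions, (4) implies (2) by Proposition~\ref{prp:Converse}.
\end{proof}

We now turn to the classes for which the criterion reduces to (AD).

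\begin{thm}
\label{prp:AD}
Let $A$ be a \ca{} of stable rank one, of real rank zero, or of finite nuclear dimension.
If $A$ satisfies \textup{(AD)}, then every homomorphism from $A$ into a Banach algebra is continuous.
Under CH, the converse holds as well.
\end{thm}
\begin{proof}
Each of the three properties passes to closed ideals.
By Theorems~\ref{prp:SR1}, \ref{prp:RR0} and~\ref{prp:DimNuc}, the ideal $A^{(k)}$ is therefore uniformly weakly $k$-divisible for every $k$.
The two statements now follow from Theorem~\ref{prp:Continuity} and Proposition~\ref{prp:Converse}(1).
\end{proof}

Recall that $\Cu(A)$ is \emph{almost divisible} if for all $x'\ll x$ and all $k$ there is $z$ with $kz\leq x$ and $x'\leq(k+1)z$.
This is part of the definition of a pure \ca{}.

\begin{prp}
If $\Cu(A)$ is almost divisible, then every homomorphism from $A$ into a Banach algebra is continuous.
\end{prp}
\begin{proof}
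The algebra $A$ is uniformly weakly $k$-divisible with bound $k+1$, for every~$k$.
By Lemma~\ref{prp:UltraPre}(2), $A_\U$ has no nonzero finite-dimensional representations.
Now apply Theorem~\ref{prp:Main}.
\end{proof}

\begin{rmk}
\label{rmk:Sharp}
The uniformity in Theorem~\ref{prp:Main} cannot be omitted.
Robert and R{\o}rdam \cite{RR13} constructed simple, unital, infinite-dimensional \ca{s} $A_n$ such that $\prod_nA_n$ has a character.
Passing to subalgebras, we may take them separable.
The character factors through the ultraproduct of the $A_n$ along some free ultrafilter.
This ultraproduct is an ideal in the corresponding ultrapower of $A:=\bigoplus_nA_n$.

Thus $A$ has no nonzero finite-dimensional representations, but it is not uniformly weakly $2$-divisible, by Lemma~\ref{prp:UltraPre}(2).
Under CH it therefore fails condition~(3), although it satisfies (AD).
\end{rmk}

The bound on the cardinality was used only to apply Esterle's theorem to the domain constructed in Proposition~\ref{prp:Converse}(2).

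\begin{qst}
\label{qst:Large}
Assume CH.
Are the conditions of Theorem~\ref{prp:Main} equivalent for \ca{s} of arbitrary cardinality?
\end{qst}

\end{document}
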